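\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PM}{\mathit{PM}}
\newcommand{\BPM}{\mathit{BPM}}
\newcommand{\Match}{\mathit{Match}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\units}{units}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cl}{cl}

\title{Optimal Size Lower Bounds for Monotone Span Programs and\\ Linear Secret Sharing Schemes for Bipartite Matching}
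\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over every field, a monotone span program that decides whether a
bipartite graph with $n$ vertices on each side has a perfect matching must have
size $2^{\Omega(n)}$. This is optimal up to the constant in the exponent, and it
improves the bound $n^{\Omega(\log n)}$ that follows from the work of Pitassi and
Robere. The bound holds even for subgraphs of an explicit graph of bounded degree,
where it is exponential in the number of input bits. It follows that linear secret
sharing schemes for perfect matching need shares of size $2^{\Omega(n)}$. The same
is true for multi-linear schemes, for schemes over finite abelian groups, and for
schemes with reconstruction of constant degree. The proof turns the planted-edge
argument of Raz and Wigderson and of Segerlind into a rank argument.
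\end{abstract}

\section{Introduction}

Span programs are a linear-algebraic model for computing Boolean
functions~\cite{KW93}. Each input variable controls some vectors, and an input is
accepted if the vectors that it makes available span a fixed target. Monotone span
programs simulate monotone formulas and monotone switching networks, and over
finite fields they are equivalent to linear secret sharing schemes
(cf.~\cite{Beimel11}).

Perfect matching is a standard test case for monotone models. Raz and Wigderson
determined its monotone formula size~\cite{RW92}, and its monotone circuit size is
known to be exponential in a power of the number of vertices~\cite{Razborov85,CGRSS25}.
Neither result applies to span programs, which can be much smaller than monotone
circuits~\cite{BGW99}. Linear algebra is also well suited to this particular
problem: Babai, G\'al and Wigderson showed that matching has non-monotone span
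programs of polynomial size over every field~\cite{BGW99}. Whether it has efficient
secret sharing schemes is one of the open problems in Beimel's
survey~\cite{Beimel11}. Even for linear schemes, the known bounds left a gap between
quasipolynomial and exponential size.

We close this gap. The monotone span program size of bipartite perfect matching is
$2^{\Theta(n)}$ over every field. Up to the constant in the exponent, a monotone span
program can do no better than to test Hall's condition one set at a time.

\subsection{Using Linear Algebra for Secret Sharing}

In a secret sharing scheme for matching, there is one party for each possible
edge. A set of parties must be able to recover the secret if its edges contain a
perfect matching, and must learn nothing otherwise. Our bound covers three classes
of schemes, defined in Section~\ref{modelSect}.

\textbf{Linear schemes.} The secret is a field element, and the shares are linear
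functions of the secret and the dealer's randomness. The least total number of
field elements in the shares is the monotone span program size.

\textbf{Multi-linear and abelian schemes.} A multi-linear scheme shares many field
elements at once, which can lower the cost per element~\cite{BBPT14}. An abelian
scheme replaces vector spaces by finite abelian groups and linear maps by
homomorphisms (cf.~\cite{JK21}). Here the cost is the total length of the shares
divided by the length of the secret.

\textbf{Schemes with low-degree reconstruction.} The dealer is unrestricted, but
each authorized set recovers the secret by evaluating a polynomial of low degree
in its shares~\cite{BOP21}.

\subsection{The Result and Comparisons with Earlier Bounds}

The main result is Theorem~\ref{payoff}. It gives explicit bipartite graphs $G_n$
of bounded degree, with $n$ vertices on each side, for which deciding whether a
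subgraph contains a perfect matching has cost $2^{\Omega(n)}$ in all three classes
(for constant degree in the third). The same bound follows for the complete
bipartite graph and for the complete graph.

Robere, Pitassi, Rossman and Cook~\cite{RPRC16} proved a lower bound of
$n^{\Omega(\log n)}$ for real monotone span programs for directed connectivity, and
Pitassi and Robere~\cite{PR18} extended it to all fields. Directed connectivity is a
monotone projection of bipartite matching, so this bound applies to matching. To our
knowledge it is the best earlier bound for bipartite matching.

Exponential bounds are known for other explicit functions, including functions in
P~\cite{RPRC16,PR17,PR18,GKRS19,dRMNPRV20}. They are obtained by composing a formula of
large Nullstellensatz degree with a two-party gadget and reducing the resulting
search problem to the function. We know of no such reduction to matching from a
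formula of polynomially large degree, and our proof does not give one.

Raz and Wigderson~\cite{RW92} proved that monotone formulas for matching have size
$2^{\Omega(n)}$. Theorem~\ref{payoff} extends this to span programs, and to graphs with
only $O(n)$ edges. In terms of the number $N$ of variables, their bound is
$2^{\Omega(\sqrt N)}$ and ours is $2^{\Omega(N)}$. Their argument also applies to
randomized communication, which ours does not.

Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS25} improved Razborov's
quasipolynomial bound for monotone circuits for matching to $2^{n^{\Omega(1)}}$. That
result and ours are incomparable, because neither model efficiently simulates the
other~\cite{BGW99,RPRC16}.

\subsection{The Technique and its Relation to Earlier Work}

Suppose that one player holds a matching and another holds a set of vertices too
small to cover it. Some edge of the matching is then uncovered, and we call it
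\emph{bad}. Raz and Wigderson~\cite{RW92} reduce set-disjointness to the search for a
bad edge. In Segerlind's formulation~\cite{Seg07}, the players choose a \emph{layout},
which plants one bad edge and places a gadget for each coordinate. When an input
has a second bad edge, it also arises from a switched layout in which that edge is
the planted one. Segerlind showed that the argument needs neither the complete
graph nor the uniform distribution. It is enough to weight the layouts so that
different planted edges account for the same input with comparable weight.

We use this idea with signed weights and exact equality. Suppose that, for each
input, the total weight of the layouts that produce it and plant $e$ is the same
for all of its bad edges $e$. These common values form a matrix $A$. The inputs
produced by one layout form a rectangle, so the part of $A$ on which $e$ is bad has
rank at most the number of layouts that plant $e$. The whole of $A$ can have much
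larger rank. By the rank method of Razborov~\cite{Razborov90} and G\'al~\cite{Gal01},
the ratio of the two ranks is a lower bound on span program size. We compute the
ranks by the factorization of lattice matrices used by Lov\'asz and Saks~\cite{LS93}.

Uniform weights on the complete graph already give $2^{\Omega(\sqrt n)}$ in
characteristic zero (Subsection~\ref{exampleSect}). For the full result we start with
a Nullstellensatz design for the pigeonhole principle on an expander, and we
alternate its signs, as in the work of Pitassi and Robere~\cite{PR17,PR18}. The new
step takes the place of their gadget composition. We blow up the expander and hide
each edge of the design among about $B$ filler edges. The filler edges are weighted by
the sign of a permutation, which preserves the required equalities. A count of
matchings then shows that each unit of degree in the design is worth a factor of $B$
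in the ratio of ranks.

\subsection{Outline of the Article}

Sections~\ref{notationSect} and~\ref{modelSect} give notation and define the models.
Section~\ref{graphSect} introduces the difficult graphs. Section~\ref{weightSect}
defines weightings and their gap, and Section~\ref{rankSect} shows that the gap
bounds the cost in each model. Section~\ref{boundSect} derives the main theorem from
Lemma~\ref{key-lemma}, which supplies a weighting of exponential gap. That weighting
is constructed in Sections~\ref{layoutSect} and~\ref{combineSect}. The design that it
uses is obtained in Section~\ref{designSect}. The only outside result needed for the
main theorem is the existence of expanders.

\subsection{Open Questions}

The question of~\cite{Beimel11} remains open for unrestricted schemes. Our argument
depends on the algebraic form of reconstruction.

The constant in our exponent is very small, while the upper bound given below is
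$2^n n^{O(1)}$. What is the correct base, and does it depend on the field?

Weighted threshold functions have monotone span programs of quasipolynomial
size~\cite{BW06}. Their search problems, like that of matching, are total for a
counting reason. Can a weighting argument give a superpolynomial lower bound for them?

\section{Notation and Expander Background}\label{notationSect}

We identify a Boolean input with the set of variables that are true. For a graph
$G$, the monotone function $\PM_G$ has one variable for each edge, and it accepts the
sets that contain a perfect matching of $G$. We write $\BPM_n$ for $\PM_{K_{n,n}}$.

\begin{definition}
A \emph{pigeonhole graph} is a simple bipartite graph $H=(P,W,E)$ with $|P|>|W|$.
The vertices of $P$ are \emph{pigeons} and those of $W$ are \emph{holes}. The set of
all matchings of $H$, including the empty one, is $\cM(H)$. For $\sigma\in\cM(H)$, the
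sets of matched pigeons and matched holes are $\dom\sigma$ and $\ran\sigma$. For a
pigeon $u$, the matching $\sigma-u$ is obtained by deleting the edge at $u$, if there
is one. For $I\subseteq P$, let $N(I)$ be the set of holes with a neighbor in $I$, and
let $\partial I$ be the set of holes with exactly one neighbor in $I$.
\end{definition}

We use the following special case of the construction of lossless expanders.

\begin{theorem}[\cite{CRVW02}]\label{expanderThm}
There are an integer $\Delta\ge1$ and a constant $\varepsilon>0$ such that, for every
sufficiently large power of two $r$, one can construct in time polynomial in $r$ a
pigeonhole graph with $r$ pigeons and $r/2$ holes in which every pigeon has degree at
most $\Delta$, and $|N(I)|\ge\frac34\Delta|I|$ for every set $I$ of at most
$\varepsilon r$ pigeons.
\end{theorem}

The constants $\Delta$ and $\varepsilon$ are fixed from now on, and $r$ always denotes a
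sufficiently large power of two.

\begin{lemma}\label{baseLemma}
One can construct in time polynomial in $r$ a pigeonhole graph $H_r$ with $r$ pigeons,
with pigeon degrees at most $\Delta$ and hole degrees at most $4\Delta$, such that
$|\partial I|\ge\Delta|I|/2$ for every set $I$ of at most $\varepsilon r$ pigeons.
\end{lemma}

\begin{proof}
In the graph of Theorem~\ref{expanderThm}, split each hole of degree $k$ into
$\lceil k/(4\Delta)\rceil$ holes of degree at most $4\Delta$. This leaves at most
$r/2+r/4<r$ holes and does not decrease any $|N(I)|$. Counting the edges at $I$ gives
$\Delta|I|\ge2|N(I)|-|\partial I|$, and the bound follows.
\end{proof}

\section{Span Programs and Secret Sharing Schemes}\label{modelSect}

Let $f$ be a monotone Boolean function. Its variables are also called parties.

\begin{definition}
A \emph{monotone span program} over a field $\F$ consists of vectors $v_1,\ldots,v_t$ in
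a finite-dimensional space over $\F$, each labeled by a variable, and a nonzero
target vector. It \emph{computes} $f$ if $f(x)=1$ exactly when the target is in the
span of the vectors with labels in $x$. Its \emph{size} is $t$.
\end{definition}

\begin{definition}
An \emph{abelian scheme} for $f$ consists of finite abelian groups $\Omega$, $S\neq0$,
and $S_e$ for each party $e$, together with a surjective homomorphism $h:\Omega\to S$
and homomorphisms $h_e:\Omega\to S_e$. With $K_x=\bigcap_{e\in x}\ker h_e$, we require
\[
h(K_x)=0\ \text{ if } f(x)=1, \qquad\qquad h(K_x)=S\ \text{ if } f(x)=0 .
\]
Its \emph{total information ratio} is $\sum_e\log|S_e|/\log|S|$.
\end{definition}

To share $s\in S$, the dealer chooses a uniform $\omega\in h^{-1}(s)$ and gives
$h_e(\omega)$ to party $e$. The two requirements express correctness and perfect
privacy. Multi-linear schemes are the special case of linear maps between vector
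spaces over one finite field.

\begin{definition}
A \emph{scheme of length $\ell$ with degree-$k$ reconstruction} for $f$ over $\F$
assigns each of $\ell$ coordinates to a party, and gives a finitely supported
distribution on $\F^\ell$ for each secret $s\in\{0,1\}$. If $f(x)=0$, the coordinates of
the parties in $x$ have the same distribution under both secrets. If $f(x)=1$, there
is a polynomial $p_x$ of degree at most $k$ in those coordinates that evaluates to $s$
on the support of the distribution for $s$, for both values of $s$.
\end{definition}

\section{The Difficult Graphs: Blown-Up Pigeonhole Graphs}\label{graphSect}

The difficult graphs are obtained from $H_r$ by two operations. One turns a
pigeonhole graph into an instance of perfect matching, and the other enlarges a
pigeonhole graph by a constant factor.

\subsection{The Graph $\Match(H)$}

Let $H=(P,W,E)$ be a pigeonhole graph. Form $H^+$ by adding, for each pigeon $u$, a new
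vertex $u'$ and a \emph{spare edge} $e_u=uu'$. Let $P'$ be the set of new vertices. The
graph $\Match(H)$ consists of $H^+$, a disjoint mirror copy of $H^+$, and an edge from
each vertex of $W\cup P'$ to its mirror image. The edges outside the first copy of
$H^+$ are \emph{auxiliary}. The graph is bipartite with $2|P|+|W|$ vertices on each side.

\begin{definition}
For $\alpha,\beta\in\cM(H)$ define two sets of edges of $\Match(H)$:
\begin{enumerate}
\item $x_\alpha$ consists of $\alpha$, the spare edges $e_u$ with $u\notin\dom\alpha$, and
all auxiliary edges.
\item $y_\beta$ consists of all edges of $H^+$ that meet
$C_\beta=\dom\beta\cup(W\setminus\ran\beta)$, and all auxiliary edges.
\end{enumerate}
An edge is \emph{bad for $(\alpha,\beta)$} if it belongs to $x_\alpha\setminus y_\beta$.
\end{definition}

\begin{lemma}\label{badLemma}
For all $\alpha,\beta\in\cM(H)$:
\begin{enumerate}
\item The set $x_\alpha$ contains a perfect matching of $\Match(H)$, and $y_\beta$ does not.
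\item The spare edge $e_u$ is bad if and only if $u\notin\dom\alpha\cup\dom\beta$.
\item If $\alpha\cup\beta$ is a matching, then every bad edge is spare.
\end{enumerate}
\end{lemma}

\begin{proof}
The non-auxiliary edges of $x_\alpha$ form a matching that covers $P$. Add its mirror
copy, and join each uncovered vertex of $W\cup P'$ to its image. This is a perfect
matching. In $y_\beta$, every edge at a pigeon meets $C_\beta$, and $|C_\beta|=|W|<|P|$, so
no matching covers $P$. The second statement is immediate from the definitions. For
the third, a bad edge that is not spare would be an edge $uw\in\alpha$. If $uw\in\beta$
then $u\in C_\beta$. Otherwise $w\notin\ran\beta$, because $\alpha\cup\beta$ is a matching,
and so $w\in C_\beta$. In both cases $uw\in y_\beta$.
\end{proof}

We say that a monotone function $f$ \emph{contains} $\Match(H)$ if fixing some of its
variables leaves the function $\PM_{\Match(H)}$. We then regard $x_\alpha$ and $y_\beta$ as
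inputs of $f$ by adding the variables fixed to $1$. Thus $f(x_\alpha)=1$, $f(y_\beta)=0$,
and the bad edges are unchanged.

\subsection{The Graph $H[B]$}

\begin{definition}
Let $H=(P,W,E)$ be a pigeonhole graph and let $B\ge2$ be an integer. The
\emph{blow-up} $H[B]$ replaces each vertex $v$ by a \emph{group} $V_v$ of $1+B\deg(v)$
vertices. It replaces each edge $e=uw$ by the complete bipartite graph between $V_u$
and $V_w$, which we call the \emph{bundle} of $e$.
\end{definition}

The blow-up has $|P|+B|E|$ pigeons and $|W|+B|E|$ holes, so it is again a pigeonhole
graph. For constant $B$, the graph $\Match(H_r[B])$ has bounded degree and at most
$3(1+B\Delta)r$ vertices on each side.

\section{Weightings and Their Gaps}\label{weightSect}

\begin{definition}
A \emph{weighting} of a bipartite graph $H$ of pigeons and holes is a function
$c:\cM(H)\to\Z$. Its \emph{marginal} at a pigeon $u$ is the weighting
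\[
c^u(\tau)=\sum_{\sigma\,:\,\sigma-u=\tau}c(\sigma).
\]
Let $\units(c)$ be the number of matchings $\sigma$ with $c(\sigma)=\pm1$. If $H$ is a
pigeonhole graph and $c\ne0$, the \emph{gap} of $c$ is
\[
\gap(c)=\frac{\units(c)}{\max_u|\supp c^u|}.
\]
\end{definition}

The denominator is positive. A largest matching $\sigma$ in the support of $c$ omits some
pigeon $u$, and then $c^u(\sigma)=c(\sigma)\neq0$.

For a weighting $c$, define an integer matrix with rows and columns indexed by
$\cM(H)$:
\[
A_c(\alpha,\beta)=\sum_{\sigma\in\cM(H)\,:\,\sigma\supseteq\alpha\cup\beta}c(\sigma).
\]
A matching $\tau$ that omits $u$ can be viewed as planting the bad edge $e_u$ in all
pairs $(\alpha,\beta)$ with $\alpha,\beta\subseteq\tau$. Then $A_{c^u}(\alpha,\beta)$ is the
total weight with which $e_u$ is planted in $(\alpha,\beta)$. The last part of the next
lemma says that this weight is the same for all bad spare edges. It is our exact
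counterpart of the switching property in~\cite{Seg07}.

\begin{lemma}[``Switching lemma'']\label{switchLemma}
Let $c$ be a weighting of a pigeonhole graph.
\begin{enumerate}
\item $A_c=Z\diag(c)Z^{\mathsf T}$, where $Z$ is an integer matrix with an integer
inverse. Hence, over every field, the rank of $A_c$ is at least $\units(c)$ and at most
$|\supp c|$.
\item If an edge that is not spare is bad for $(\alpha,\beta)$, then $A_c(\alpha,\beta)=0$.
\item If $e_u$ is bad for $(\alpha,\beta)$, then $A_c(\alpha,\beta)=A_{c^u}(\alpha,\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z(\alpha,\sigma)$ be $1$ if $\alpha\subseteq\sigma$ and $0$ otherwise. The factorization
restates the definition of $A_c$. When the matchings are listed by size, $Z$ is
triangular with ones on the diagonal. In the second case, $\alpha\cup\beta$ is not a
matching by Lemma~\ref{badLemma}, so the sum defining $A_c(\alpha,\beta)$ is empty. In the
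third case, $\alpha\cup\beta$ has no edge at $u$. Therefore $\sigma\supseteq\alpha\cup\beta$ if
and only if $\sigma-u\supseteq\alpha\cup\beta$, and we group the terms by $\sigma-u$.
\end{proof}

\section{From Weightings to Lower Bounds}\label{rankSect}

The first part of the next lemma is the rank method of~\cite{Razborov90,Gal01}, applied
to $A_c$. Extensions of span program bounds to multi-linear schemes and to polynomial
reconstruction appear in~\cite{BBPT14} and~\cite{BOP21}. We give all the proofs.

\begin{lemma}\label{rankLemma}
Let $c$ be a nonzero weighting of a pigeonhole graph $H$, and let $f$ contain $\Match(H)$.
\begin{enumerate}
\item Every monotone span program for $f$, over any field, has size at least $\gap(c)$.
\item Every abelian scheme for $f$ has total information ratio at least $\gap(c)$.
\item Every scheme for $f$ of length $\ell$ with degree-$k$ reconstruction, over any
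field, satisfies $k(\ell+1)^k\ge\gap(c)$.
\end{enumerate}
\end{lemma}

\subsection{The Proof of Lemma~\ref{rankLemma}}

Write $\cM=\cM(H)$ and $R=\max_u|\supp c^u|$.

\medskip\noindent\textbf{Span programs.}
Suppose that there are functions $a_j,b_j:\cM\to\F$ and variables $e(j)$ such that, for
all $\alpha$ and $\beta$,
\begin{equation}\label{tiling}
\sum_{j=1}^t a_j(\alpha)b_j(\beta)=1,
\qquad\text{and}\qquad
a_j(\alpha)b_j(\beta)\ne0\ \Longrightarrow\ e(j)\text{ is bad for }(\alpha,\beta).
\end{equation}
Then $A_c=\sum_j\diag(a_j)A_c\diag(b_j)$ over $\F$. By Lemma~\ref{switchLemma}, the $j$th
summand is zero if $e(j)$ is not a spare edge, and it equals
$\diag(a_j)A_{c^u}\diag(b_j)$ if $e(j)=e_u$. Each summand therefore has rank at most $R$.
So $\units(c)\le tR$, that is, $t\ge\gap(c)$.

Now take a span program with vectors $v_j$, labels $e(j)$ and target $v$. Since
$f(x_\alpha)=1$, we can write $v=\sum_ja_j(\alpha)v_j$, with $a_j(\alpha)=0$ whenever
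$e(j)\notin x_\alpha$. Since $f(y_\beta)=0$, some linear functional $\phi_\beta$ has
$\phi_\beta(v)=1$ and vanishes on every $v_j$ with $e(j)\in y_\beta$. Setting
$b_j(\beta)=\phi_\beta(v_j)$ gives~\eqref{tiling}.

\medskip\noindent\textbf{Low-degree reconstruction.}
By privacy, for each $\beta$ there are possible share vectors $z_\beta^0$ and $z_\beta^1$,
for the secrets $0$ and $1$, that agree on the coordinates of the parties in $y_\beta$. By
correctness, $p_{x_\alpha}(z_\beta^1)-p_{x_\alpha}(z_\beta^0)=1$.

Order the parties. Take one index $j=(\mu,e)$ for each monomial $\mu$ of degree at most
$k$ and each party $e$ that owns a coordinate of $\mu$, and put $e(j)=e$. Let $a_j(\alpha)$
be the coefficient of $\mu$ in $p_{x_\alpha}$. Let
$b_j(\beta)=\mu(z^1_\beta)-\mu(z^0_\beta)$ if $e$ is the first party of $\mu$ outside
$y_\beta$, and let $b_j(\beta)=0$ otherwise. A monomial with no party outside $y_\beta$
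contributes nothing to the difference. Hence~\eqref{tiling} holds with
$t\le k(\ell+1)^k$.

\medskip\noindent\textbf{Abelian schemes.}
Here the size of an image takes the place of rank. For a suitable integer $q$, choose
a surjective homomorphism $\pi:\Lambda\to S$ from $\Lambda=\Z^q$, and an injective
homomorphism $\iota:S\to T$ into $T=(\mathbb{Q}/\Z)^q$.

Since $h(K_{x_\alpha})=0$, the map $\iota h$ factors through the image of $\Omega$ in
$\bigoplus_{e\in x_\alpha}S_e$. A homomorphism into the divisible group $T$ extends from a
subgroup to the whole group. So there are homomorphisms $\rho_{\alpha,e}:S_e\to T$, zero for
$e\notin x_\alpha$, with $\iota h=\sum_e\rho_{\alpha,e}h_e$. Since $h(K_{y_\beta})=S$ and $\Lambda$
is free, there is a homomorphism $\kappa_\beta:\Lambda\to K_{y_\beta}$ with
$h\kappa_\beta=\pi$. Therefore
\[
\iota\pi=\sum_e\rho_{\alpha,e}\,h_e\,\kappa_\beta ,
\]
and the term for $e$ vanishes unless $e$ is bad for $(\alpha,\beta)$.

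Let $\Theta:\Lambda^{\cM}\to T^{\cM}$ be the homomorphism whose $(\alpha,\beta)$ block is
$A_c(\alpha,\beta)\,\iota\pi$. The matrices $Z^{\mathsf T}$ and $Z$ act as automorphisms of
$\Lambda^{\cM}$ and $T^{\cM}$. So the image of $\Theta$ has size
$\prod_\sigma|c(\sigma)S|\ge|S|^{\units(c)}$.

We also have $\Theta=\sum_e\Theta_e$, where $\Theta_e$ has blocks
$A_c(\alpha,\beta)\rho_{\alpha,e}h_e\kappa_\beta$. By Lemma~\ref{switchLemma}, $\Theta_e=0$ unless
$e$ is spare, and for $e=e_u$ we may replace $A_c$ by $A_{c^u}$ in the blocks. Then $\Theta_e$
factors through $S_e^{\supp c^u}$: it sends $(\lambda_\beta)_\beta$ first to
\[
g_\tau=c^u(\tau)\sum_{\beta\subseteq\tau}h_e\kappa_\beta(\lambda_\beta)
\qquad(\tau\in\supp c^u),
\]
and then to $\bigl(\sum_{\tau\supseteq\alpha}\rho_{\alpha,e}(g_\tau)\bigr)_\alpha$. Its image has
size at most $|S_e|^R$. Thus $|S|^{\units(c)}\le\prod_e|S_e|^R$, and taking logarithms
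finishes the proof. \qed

\subsection{An Example: Uniform Weights}\label{exampleSect}

This example is not used later, but it shows the connection with~\cite{RW92,Seg07}. Let
$H=K_{m+1,m}$, and give weight $(-1)^jj!$ to each matching that leaves $j$ holes free. If
$\tau$ omits $u$ and leaves $j\ge1$ holes free, then
\[
c^u(\tau)=(-1)^jj!+j\cdot(-1)^{j-1}(j-1)!=0 .
\]
So $c^u$ is the indicator of the $m!$ bijections from the other pigeons to the holes.
These play the role of the layouts of the disjointness reduction that plant $e_u$. If
$\alpha\cup\beta$ is a matching with $j$ free holes, there are $j+1$ bad edges, and each is
planted by exactly $A_c(\alpha,\beta)=j!$ of the bijections containing $\alpha\cup\beta$.

In characteristic zero, $A_c$ has full rank. There are $m!\binom{m+1}{j+1}/j!$ matchings
with $j$ free holes, so the argument above bounds the span program size from below by
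\[
\sum_{j=0}^m\frac{1}{j!}\binom{m+1}{j+1}\ \ge\ 2^{\lfloor\sqrt{m/2}\rfloor}.
\]
This weighting has two limitations. The weights $j!$ vanish in small characteristic,
and the terms of the sum stop growing near $j=\sqrt m$.

\section{The Key Lemma and the Lower Bound}\label{boundSect}

\begin{lemma}[proof in Section~\ref{combineSect}]\label{key-lemma}
There is an integer $B\ge2$ such that, for every sufficiently large power of two $r$,
the graph $H_r[B]$ has a weighting $c$ with $\gap(c)\ge2^r$.
\end{lemma}

\subsection{The Lower Bound}

\begin{theorem}\label{payoff}
There are constants $C>0$ and $\Delta^*$ such that, for all sufficiently large $n$, one
can construct in time polynomial in $n$ a bipartite graph $G_n$ with $n$ vertices on each
side and maximum degree at most $\Delta^*$ for which the following holds. Let $f$ be
$\PM_{G_n}$, or $\BPM_n$, or any other monotone function that becomes $\PM_{G_n}$ when some
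of its variables are fixed. Then:
\begin{enumerate}
\item Every monotone span program for $f$, over any field, has size at least $2^{Cn}$.
\item Every abelian scheme for $f$, and in particular every multi-linear scheme, has total
information ratio at least $2^{Cn}$.
\item Every scheme for $f$ with degree-$k$ reconstruction, over any field, has length at
least $2^{Cn/k-1}-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $B$ from Lemma~\ref{key-lemma}, and put $C=1/(6(1+B\Delta))$. Let $r$ be the largest
power of two with $3(1+B\Delta)r\le n$, so that $r\ge Cn$. Obtain $G_n$ from
$\Match(H_r[B])$ by adding disjoint edges on new vertices until each side has $n$ vertices.
Its degree is bounded in terms of $B$ and $\Delta$. Fixing the added edges to $1$ shows that
$f$ contains $\Match(H_r[B])$. Apply Lemma~\ref{rankLemma} to the weighting of
Lemma~\ref{key-lemma}, using $k^{1/k}\le2$ in the third part.
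\end{proof}

The bound is optimal up to the value of $C$. By Hall's theorem, $\BPM_n$ is the
conjunction, over all sets $I$ of left vertices, of the condition that $I$ has at least
$|I|$ neighbors. Each condition is a threshold of disjunctions, so it has a monotone
formula of polynomial size~\cite{Valiant84}. Monotone span programs over any field
simulate monotone formulas with no increase in size~\cite{KW93}. Hence $\BPM_n$ has
monotone span programs of size $2^nn^{O(1)}$.

\subsection{Dense Host Graphs}

The reduction of~\cite{Seg07} is designed to work inside a dense structure chosen by an
adversary. Our bound also holds in every dense host graph. We use a theorem of Fox and
Sudakov~\cite{FS09}: a graph with $N$ vertices and at least $\delta\binom N2$ edges contains
every bipartite graph with $t$ vertices and maximum degree $d\ge1$, provided that
$N\ge8d\delta^{-d}t$.

\begin{corollary}
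For every $\delta\in(0,1]$ there is $\gamma>0$ such that the following holds for all
sufficiently large $N$. Let $G$ have $N$ vertices and at least $\delta\binom N2$ edges, and
let $n=\lfloor\gamma N\rfloor$. Then the three bounds of Theorem~\ref{payoff} hold for the
function that decides whether a subgraph of $G$ has a matching with $n$ edges.
\end{corollary}

\begin{proof}
For $\gamma=\delta^{\Delta^*}/(16\Delta^*)$, the graph $G$ contains a copy of $G_n$. Fixing all
other edges to $0$ leaves $\PM_{G_n}$.
\end{proof}

\section{Signed Layouts}\label{layoutSect}

For the rest of the article, $H=H_r=(P,W,E)$ and $D=\lfloor\varepsilon r/4\rfloor$. We build
weightings of $H[B]$ from two ingredients. The first is a Nullstellensatz design
(cf.~\cite{Buss98}) with integer values.

\begin{lemma}[``Design lemma'', proof in Section~\ref{designSect}]\label{designLemma}
There is an integer-valued function $d$ on the matchings of $H$ with at most $D$ edges such
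that $d(\emptyset)=1$ and, whenever $|\sigma|<D$ and $u\in P\setminus\dom\sigma$,
\[
d(\sigma)=\sum_{w\in N(\{u\})\setminus\ran\sigma}d(\sigma\cup\{uw\}).
\]
\end{lemma}

Define a weighting $d_*$ of $H$ by $d_*(\sigma)=(-1)^{|\sigma|}d(\sigma)$ for $|\sigma|\le D$, and
$d_*(\sigma)=0$ otherwise. By the lemma,
\begin{equation}\label{designMarginal}
d_*(\emptyset)=1,\qquad\text{and}\qquad d_*^u(\tau)\ne0\ \Longrightarrow\ |\tau|=D .
\end{equation}
Thus $d_*$ is nonzero on the empty matching, while its marginals are supported on matchings
with $D$ edges. We will turn this difference in size into a difference in number.

The second ingredient is a weighting of $K_{B,B}$ that has no nonzero marginals and is
supported on nearly perfect matchings. It is the orientation cycle of the $B\times(B+1)$
chessboard complex (cf.~\cite{BLVZ94}), with the extra column standing for ``unmatched''.

\begin{definition}
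Number the pigeons and the holes of $K_{B,B}$ from $1$ to $B$. For a permutation $\pi$ of
$\{0,1,\ldots,B\}$, let $\sigma_\pi$ be the matching that joins pigeon $i\ge1$ to hole $\pi(i)$
whenever $\pi(i)\ne0$. The matching $\sigma_\pi$ determines $\pi$. The \emph{filler} is the
weighting $s$ with $s(\sigma_\pi)=\sgn\pi$, and with $s=0$ on all other matchings.
\end{definition}

\begin{lemma}\label{fillerLemma}
The filler is $\pm1$ on the matchings with $B-1$ or $B$ edges and is zero elsewhere. All of
its marginals are zero.
\end{lemma}

\begin{proof}
Write a matching as a map from the pigeons to $\{0,\ldots,B\}$, with $0$ for an unmatched
pigeon. It has the form $\sigma_\pi$ exactly when this map is injective, that is, when at most
one pigeon is unmatched. To compute a marginal at pigeon $i$, fix the values of the other
$B-1$ pigeons. If they are not distinct, every term is zero. Otherwise two values remain
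for $\pi(i)$ and $\pi(0)$. The two ways to assign them give opposite signs.
\end{proof}

\begin{definition}
A \emph{layout} $L$ of $H[B]$ chooses a \emph{representative} in each group $V_v$, and divides
the other vertices of $V_v$ into ordered $B$-tuples, one for each edge of $H$ at $v$. The
representatives span a copy of $H$. For each $e\in E$, the two tuples for $e$ span a copy of
$K_{B,B}$ inside the bundle of $e$. These $1+|E|$ vertex-disjoint graphs are the \emph{parts}
of $L$.

Suppose that each edge of $\sigma\in\cM(H[B])$ lies in a part. Let $\sigma_0$ and $\sigma_e$,
$e\in E$, be the matchings that $\sigma$ induces on the parts, and put
\[
c_L(\sigma)=d_*(\sigma_0)\prod_{e\in E}s(\sigma_e).
\]
For all other $\sigma$, put $c_L(\sigma)=0$.
\end{definition}

Let $n_e(\sigma)$ be the number of edges of $\sigma$ in the bundle of $e$. The next two sets of
matchings do not depend on a layout:
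\begin{align*}
\cO&=\{\sigma\in\cM(H[B]) : n_e(\sigma)=B-1\text{ for all }e\},\\
\cT&=\{\sigma\in\cM(H[B]) : B-1\le n_e(\sigma)\le B+1\text{ for all }e,\
\text{ and }|\sigma|\ge(B-1)|E|+D\}.
\end{align*}

\begin{lemma}\label{layoutLemma}
For every layout $L$:
\begin{enumerate}
\item The values of $c_L$ on $\cO$ lie in $\{-1,0,1\}$ and are not all zero.
\item For every pigeon $u$ of $H[B]$, the support of $c_L^u$ is contained in $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c_L(\sigma)\ne0$, then $|\sigma_e|\ge B-1$ for every $e$. If also $\sigma\in\cO$, this forces
$\sigma_0=\emptyset$ and $|\sigma_e|=B-1$. Conversely, every choice of matchings $\sigma_e$ with
$B-1$ edges, together with $\sigma_0=\emptyset$, gives a member of $\cO$ of weight $\pm1$.

The parts are vertex-disjoint. Therefore $c_L^u$ is given by the same product as $c_L$, with
the factor for the part containing $u$ replaced by its marginal at $u$. If $u$ is not a
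representative, that marginal is zero by Lemma~\ref{fillerLemma}. If $u$ is a representative
and $c_L^u(\tau)\ne0$, then $|\tau_0|=D$ by~\eqref{designMarginal}, and each $\tau_e$ has $B-1$ or
$B$ edges. The matching $\tau_0$ has at most one edge in each bundle, so $\tau\in\cT$.
\end{proof}

\section{Combining the Layouts}\label{combineSect}

We now add the weightings of many layouts. Their supports spread over $\cO$, while all of
their marginals stay inside $\cT$. The set $\cT$ is the smaller one, because a matching does
not record which edges of a bundle came from the design and which from the filler.

\begin{lemma}[``Counting lemma'']\label{countLemma}
With $K=3(4\Delta+1)^2$, we have $|\cT|\le K^{|E|}B^{-D}|\cO|$.
\end{lemma}

\begin{proof}
Fix numbers $(n_e)_{e\in E}$, and put $f_v=|V_v|-\sum_{e\ni v}n_e$ for each vertex $v$ of $H$. If
some $f_v$ is negative, no matching has these bundle sizes. Otherwise such a matching is
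specified by choosing in each $V_v$ disjoint sets of sizes $n_e$, for $e\ni v$, and then a
bijection in each bundle. Every edge of $H$ has two ends, so the number of choices is
\[
\prod_v\frac{|V_v|!}{f_v!\prod_{e\ni v}n_e!}\cdot\prod_en_e!
\ =\ \frac{\prod_v|V_v|!}{\prod_vf_v!\,\prod_en_e!}.
\]
Put $Q=\prod_v|V_v|!\,/\,((B-1)!)^{|E|}$. For $\cO$ we have $f_v=\deg(v)+1\le4\Delta+1$, and so
$f_v!\le(4\Delta+1)^{\deg(v)}$. Thus
\[
|\cO|\ge Q\,(4\Delta+1)^{-2|E|}.
\]
The members of $\cT$ have at most $3^{|E|}$ different sequences $(n_e)$. Each sequence satisfies
$n_e!\ge(B-1)!\,B^{\,n_e-(B-1)}$ for all $e$, and $\sum_e(n_e-(B-1))\ge D$. Using $f_v!\ge1$, we get
\[
|\cT|\le3^{|E|}\,Q\,B^{-D}.
\]
The two bounds give the lemma.
\end{proof}

\subsection{The Proof of Lemma~\ref{key-lemma}}

Let $\Gamma$ be the group of permutations of the vertices of $H[B]$ that preserve each $V_v$. It
acts on matchings and on layouts, and $c_{gL}(g\sigma)=c_L(\sigma)$ for all $g\in\Gamma$. It is
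transitive on $\cO$: given two members, pair their edges bundle by bundle, and then pair their
unmatched vertices group by group. Hence the number $k$ of layouts $L$ with $c_L(\sigma)\ne0$ is
the same for all $\sigma\in\cO$. By Lemma~\ref{layoutLemma}, $k\ge1$.

Select each layout independently with probability $1/k$, and let $c$ be the sum of $c_L$ over the
selected layouts. Fix $\sigma\in\cO$. The probability that exactly one of its $k$ layouts is
selected is $1$ if $k=1$, and is $(1-1/k)^{k-1}>1/3$ otherwise. When this happens,
$c(\sigma)=\pm1$. So some selection gives
\[
\units(c)\ge|\cO|/3 .
\]
Marginals are linear in the weighting, so Lemma~\ref{layoutLemma} gives $\supp c^u\subseteq\cT$
for every $u$. By Lemma~\ref{countLemma} and $|E|\le\Delta r$,
\[
\gap(c)\ \ge\ \frac{|\cO|}{3|\cT|}\ \ge\ \frac{B^D}{3K^{\Delta r}} .
\]
For large $r$ we have $D\ge\varepsilon r/5$. With $B=\lceil(6K^\Delta)^{5/\varepsilon}\rceil$, which does
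not depend on $r$, the last quantity is at least $6^r/3\ge2^r$. \qed

\section{Designs over the Integers}\label{designSect}

It remains to prove Lemma~\ref{designLemma}. Over a field, designs of linear degree follow from the
polynomial calculus lower bound of Mik\v sa and Nordstr\"om~\cite{MN15}, which builds on the method
of Alekhnovich and Razborov~\cite{AR03}. We adapt their closure argument to the rings $\Z/q\Z$, and
then pass to $\Z$.

\subsection{Closed Sets}

\begin{definition}
A set of pigeons is \emph{small} if it has at most $\varepsilon r/2$ elements. A small set $J$ is
\emph{closed} if every small set $I$ with $\partial I\subseteq N(J)$ is contained in $J$. An
\emph{$I$-matching} is a matching of $H$ whose domain is exactly $I$.
\end{definition}

\begin{lemma}\label{closedLemma}
\leavevmode
\begin{enumerate}
\item The empty set is closed, and the intersection of two closed sets is closed.
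\item Every set of at most $D$ pigeons is contained in a closed set.
\item If $J$ is closed and $I$ is small, there is an $(I\setminus J)$-matching that uses no hole
of $N(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonempty small set $I$ has $\partial I\ne\emptyset$, so the empty set is closed. If $J$ and $J'$ are
closed and $I$ is small with $\partial I\subseteq N(J\cap J')$, then $I$ lies in both $J$ and $J'$.

Let $|U|\le D$, and consider the sets $J\supseteq U$ with $|J|\le\varepsilon r$ and
$\partial J\subseteq N(U)$. The set $U$ is one of them. Choose a maximal one, $J$. By
Lemma~\ref{baseLemma}, $\Delta|J|/2\le|\partial J|\le\Delta|U|$, so $J$ is small. Let $I$ be small with
$\partial I\subseteq N(J)$. A hole of $\partial(I\cup J)$ must have its neighbor in $J$, since otherwise
it would lie in $\partial I\setminus N(J)$. Therefore
$\partial(I\cup J)\subseteq\partial J\subseteq N(U)$. Also $|I\cup J|\le\varepsilon r$, so maximality gives
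$I\subseteq J$. Thus $J$ is closed.

For the last part, let $I'=I\setminus J$. If $I'$ is nonempty, then $\partial I'$ contains a hole outside
$N(J)$, because $J$ is closed. Match this hole to its only neighbor in $I'$, remove that pigeon from
$I'$, and repeat. A chosen hole is adjacent to none of the remaining pigeons, so no hole is chosen
twice.
\end{proof}

If the domain of a matching $\sigma$ lies in some closed set, let $\cl(\sigma)$ be the smallest closed
set that contains it. We call this the \emph{closure} of $\sigma$.

\subsection{Null Combinations}

Fix an integer $q\ge2$. A \emph{combination} is a formal sum $p=\sum_\sigma p_\sigma[\sigma]$ over the
matchings of $H$, with coefficients in $\Z/q\Z$. Its \emph{terms} are the $\sigma$ with $p_\sigma\ne0$. Its
value at a matching $\mu$ is $p(\mu)=\sum_{\sigma\subseteq\mu}p_\sigma$. For a closed set $I$, we say that $p$
is \emph{$I$-null} if the domain of each term lies in $I$ and $p(\mu)=0$ for every $I$-matching $\mu$. If
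$J\subseteq I$ are closed, then every $J$-null combination is $I$-null.

\begin{lemma}\label{peelLemma}
Let $I$ be closed. If $p$ is $I$-null and no term of $p$ has closure $I$, then $p$ is a sum of
combinations each of which is $J$-null for some closed $J\subsetneq I$.
\end{lemma}

\begin{proof}
Let $\mathcal{C}(p)$ be the family of closed sets that are contained in the closure of some term of $p$.
All of them are proper subsets of $I$. We use induction on $|\mathcal{C}(p)|$. If the family is empty,
then $p=0$.

Otherwise let $J$ be a maximal member. By Lemma~\ref{closedLemma} there is an $(I\setminus J)$-matching
$\tau$ that avoids $N(J)$. Writing $\sigma|_J$ for the edges of $\sigma$ at the pigeons of $J$, put
\[
p'=\sum_{\sigma\,:\,\sigma|_{I\setminus J}\subseteq\tau}p_\sigma\,[\sigma|_J].
\]
For each $J$-matching $\mu$, the union $\mu\cup\tau$ is an $I$-matching, and $p'(\mu)=p(\mu\cup\tau)=0$. So
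$p'$ is $J$-null, and $p-p'$ is $I$-null.

A term of $p$ with closure $J$ contributes itself to $p'$. Any other term $\sigma$ has
$\cl(\sigma)\not\supseteq J$, by the maximality of $J$, and so
\[
\cl(\sigma|_J)\subseteq\cl(\sigma)\cap J\subsetneq J .
\]
Subtracting $p'$ therefore removes all terms with closure $J$, and it creates only terms whose closure
is a proper subset of $J$. Hence $\mathcal{C}(p-p')\subseteq\mathcal{C}(p)\setminus\{J\}$, and the induction
hypothesis applies to $p-p'$.
\end{proof}

\begin{lemma}\label{constantLemma}
Suppose that $a[\emptyset]=\sum_Ip_I$, where $a\in\Z/q\Z$, the sum is over the closed sets, and each $p_I$
is $I$-null. Then $a=0$.
\end{lemma}

\begin{proof}
Suppose that $p_I\neq0$ for some nonempty $I$, and take such an $I$ of largest size. A matching with
closure $I$ is not a term of any other $p_{I'}$, since that would require $I\subsetneq I'$. It is also
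not the empty matching, whose closure is empty. So it is not a term of $p_I$ either. By
Lemma~\ref{peelLemma}, we can absorb $p_I$ into the summands for smaller closed sets. After finitely
many such steps only $p_\emptyset$ remains. Its value at the empty matching is both $a$ and $0$.
\end{proof}

\subsection{The Proof of Lemma~\ref{designLemma}}

Let $F$ be the free abelian group with a generator $[\sigma]$ for each matching of $H$ with at most $D$
edges. Let $F_0$ be the subgroup generated by the elements
\[
g_{\sigma,u}=[\sigma]-\sum_{w\in N(\{u\})\setminus\ran\sigma}[\sigma\cup\{uw\}]
\qquad(|\sigma|<D,\ u\notin\dom\sigma).
\]
We need a homomorphism $d:F/F_0\to\Z$ that sends $[\emptyset]$ to $1$.

The quotient of $F/F_0$ by its torsion subgroup is free of finite rank. If the coordinates of
$[\emptyset]$ in this quotient have greatest common divisor $1$, then $d$ exists. If not, then for some
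prime $p$ we have $[\emptyset]=pz+t$ in $F/F_0$, where $t$ has finite order $a\ge1$. Multiplying by $a$
gives
\[
a[\emptyset]\in F_0+apF .
\]
Reduce modulo $q=ap$. By Lemma~\ref{closedLemma}, each set $\dom\sigma\cup\{u\}$ lies in a closed set $I$.
The combination $g_{\sigma,u}$ is $I$-null, because an $I$-matching that contains $\sigma$ contains exactly
one of the matchings $\sigma\cup\{uw\}$, and an $I$-matching that does not contain $\sigma$ contains none.
Lemma~\ref{constantLemma} now gives $a\equiv0\pmod{ap}$, which is false. \qed

\section{Debriefing}

The pro of charges only the spare edges. The lower bounds for span programs and abelian schemes
therefore hold even if all other parties receive vectors or shares at no cost. The smallest case of
Subsection~\ref{exampleSect} is familiar. For $H=K_{2,1}$, the minimal ways to match both pigeons in
$H^+$ form a path on four parties, and the bound says that the two middle parties together need three
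field elements. This is the linear case of the inequality of Capocelli, De Santis, Gargano and
Vaccaro~\cite{CDGV93}.

We have not optimized the constant $C$. Lemma~\ref{countLemma} discards the factorials $f_v!$ in the
count of $\cT$ and treats all $3^{|E|}$ sequences of bundle sizes as equally expensive. The design also
has degree only a small fraction of $|E|$. We pay for these losses by taking $B$ large, which
multiplies the number of vertices by $B$ but the exponent only by $\log B$. A sharper count would
improve $C$, though it seems unlikely to reach the correct base.

\begin{thebibliography}{99}\small

\bibitem{AR03} M.~Alekhnovich and A.~Razborov. Lower bounds for polynomial calculus: non-binomial
case. \emph{Proc. Steklov Inst. Math.}, 242, 2003.

\bibitem{BGW99} L.~Babai, A.~G\'al, and A.~Wigderson. Superpolynomial lower bounds for monotone span
programs. \emph{Combinatorica}, 19, 1999.

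\bibitem{Beimel11} A.~Beimel. Secret-sharing schemes: a survey. In \emph{Coding and Cryptology
(IWCC)}, 2011.

\bibitem{BBPT14} A.~Beimel, A.~Ben-Efraim, C.~Padr\'o, and I.~Tyomkin. Multi-linear secret-sharing
schemes. In \emph{TCC}, 2014.

\bibitem{BOP21} A.~Beimel, H.~Othman, and N.~Peter. Quadratic secret sharing and conditional
disclosure of secrets. In \emph{CRYPTO}, 2021.

\bibitem{BW06} A.~Beimel and E.~Weinreb. Monotone circuits for monotone weighted threshold functions.
\emph{Inform. Process. Lett.}, 97, 2006.

\bibitem{BLVZ94} A.~Bj\"orner, L.~Lov\'asz, S.~Vre\'cica, and R.~\v Zivaljevi\'c. Chessboard complexes
and matching complexes. \emph{J. London Math. Soc.}, 49, 1994.

\bibitem{Buss98} S.~Buss. Lower bounds on Nullstellensatz proofs via designs. In \emph{Proof
Complexity and Feasible Arithmetics}, AMS, 1998.

\bibitem{CRVW02} M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson. Randomness conductors and
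constant-degree lossless expanders. In \emph{STOC}, 2002.

\bibitem{CDGV93} R.~Capocelli, A.~De Santis, L.~Gargano, and U.~Vaccaro. On the size of shares for
secret sharing schemes. \emph{J. Cryptology}, 6, 1993.

\bibitem{CGRSS25} B.~Cavalar, M.~G\"o\"os, A.~Riazanov, A.~Sofronova, and D.~Sokolov. Monotone circuit
complexity of matching. Preprint, 2025.

\bibitem{dRMNPRV20} S.~de Rezende, O.~Meir, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and M.~Vinyals.
Lifting with simple gadgets and applications to circuit and proof complexity. In \emph{FOCS}, 2020.

\bibitem{FS09} J.~Fox and B.~Sudakov. Density theorems for bipartite graphs and related Ramsey-type
results. \emph{Combinatorica}, 29, 2009.

\bibitem{Gal01} A.~G\'al. A characterization of span program size and improved lower bounds for
monotone span programs. \emph{Computational Complexity}, 10, 2001.

\bibitem{GKRS19} M.~G\"o\"os, P.~Kamath, R.~Robere, and D.~Sokolov. Adventures in monotone complexity
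and TFNP. In \emph{ITCS}, 2019.

\bibitem{JK21} A.~Jafari and S.~Khazaei. On abelian and homomorphic secret sharing schemes.
\emph{J. Cryptology}, 34, 2021.

\bibitem{KW93} M.~Karchmer and A.~Wigderson. On span programs. In \emph{Structure in Complexity
Theory}, 1993.

\bibitem{LS93} L.~Lov\'asz and M.~Saks. Communication complexity and combinatorial lattice theory.
\emph{J. Comput. System Sci.}, 47, 1993.

\bibitem{MN15} M.~Mik\v sa and J.~Nordstr\"om. A generalized method for proving polynomial calculus
degree lower bounds. In \emph{CCC}, 2015.

\bibitem{PR17} T.~Pitassi and R.~Robere. Strongly exponential lower bounds for monotone computation.
In \emph{STOC}, 2017.

\bibitem{PR18} T.~Pitassi and R.~Robere. Lifting Nullstellensatz to monotone span programs over any
field. In \emph{STOC}, 2018.

\bibitem{RW92} R.~Raz and A.~Wigderson. Monotone circuits for matching require linear depth.
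\emph{J. ACM}, 39, 1992.

\bibitem{Razborov85} A.~Razborov. Lower bounds on monotone complexity of the logical permanent.
\emph{Math. Notes}, 37, 1985.

\bibitem{Razborov90} A.~Razborov. Applications of matrix methods to the theory of lower bounds in
computational complexity. \emph{Combinatorica}, 10, 1990.

\bibitem{RPRC16} R.~Robere, T.~Pitassi, B.~Rossman, and S.~Cook. Exponential lower bounds for monotone
span programs. In \emph{FOCS}, 2016.

\bibitem{Seg07} N.~Segerlind. Nearly-exponential size lower bounds for symbolic quantifier elimination
algorithms and OBDD-based proofs of unsatisfiability. arXiv:cs/0701054, 2007.

\bibitem{Valiant84} L.~Valiant. Short monotone formulae for the majority function.
\emph{J. Algorithms}, 5, 1984.

\end{thebibliography}

\end{document}
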